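\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem 1}
\newtheorem*{cor}{Corollary 2}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\hua{\mathcal}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\CC{\mathbb C}
\def\kk{\mathbf k}\def\TT{\mathbf T}\def\Tri{\bigtriangleup}
\def\B{\mathfrak B}\def\hh{\mathfrak h}
\def\A{\hua A}\def\C{\hua C}\def\D{\hua D}\def\E{\hua E}\def\F{\hua F}
\def\LL{\hua L}\def\PP{\hua P}\def\U{\hua U}\def\V{\hua V}
\def\Hom{\operatorname{Hom}}\def\Ext{\operatorname{Ext}}
\def\Stab{\operatorname{Stab}}\def\Br{\operatorname{Br}}
\def\Cone{\operatorname{Cone}}\def\fib{\operatorname{fib}}
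\def\per{\operatorname{per}}\def\ind{\operatorname{ind}}
\def\Sp{\operatorname{Sp}}\def\colim{\operatorname{colim}}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\def\numbers{\begin{enumerate}[label=\arabic*{$^\circ$}.]}
\def\ends{\end{enumerate}}

\title[Decorated closed surfaces]{Decorated closed surfaces:\\ Hitchin bases versus stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $C$ be a compact Riemann surface of genus at least two. A general point of an ADE Hitchin base of $C$ decorates $C$ with branch points and determines a perverse schober on it. We construct a Fukaya category $\D$ of the closed surface with coefficients in this schober, defined over a Novikov field. We prove that the period map lifts to the space of stability conditions on $\D$, over the universal cover of the locus of smooth cameral covers. For $\mathrm{SL}_N$ the lift exists over all smooth spectral curves.

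\vskip .3cm
{\parindent=0pt \it Key words:} stability conditions, Hitchin systems, perverse schobers, decorated surfaces, semistable reduction
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Decorated surfaces and quadratic differentials}
Qiu \cite{Q} described the 3-Calabi--Yau category of an unpunctured marked surface by means of a finite set $\Tri$ of decorations. Arcs between decorations give spherical objects, and braid twists give spherical twists. The decorations are the zeros of a quadratic differential. A main purpose of this dictionary is to understand the theorem of Bridgeland--Smith \cite{BS}, that such differentials are stability conditions whose central charges are periods (cf.\ \cite{KQ}).

These works need poles, which provide ideal triangulations, quivers and finite hearts. A holomorphic differential on a closed surface provides none of them. That case was settled by Haiden \cite{H}, with a category obtained by deformation.

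\subsection{Hitchin bases}
Holomorphic quadratic differentials form the Hitchin base of $\mathrm{SL}_2$. For a simply laced Dynkin diagram, with Cartan algebra $\hh$ and Weyl group $W$, the Hitchin base of a compact curve $C$ is
\[
H^0\big(C,(\hh\otimes K_C)/W\big)=\bigoplus_j H^0(C,K_C^{d_j}).
\]
Its points are $\hh$-valued holomorphic $1$-forms $\lambda$, defined up to $W$. Diaconescu--Donagi--Pantev \cite{DDP} attach to $\lambda$ a Calabi--Yau threefold fibred over $C$, whose periods are those of $\lambda$. The work of Gaiotto--Moore--Neitzke \cite{GMN} and ideas of Kontsevich predict that these periods are central charges of stability conditions. See Haiden--Katzarkov--Simpson \cite[\S1]{HKS}, where the proposed category is a Fukaya category of $C$ with coefficients in a perverse schober.

The higher rank results in the literature concern surfaces with poles or boundary. Categories were studied by Smith \cite{S} and Christ \cite{C4}. The conjecture of \cite{HKS} is verified there for a triangle and a hexagon with constant $A_2$ coefficients. Wu \cite{W} treats polynomial cubic differentials whose zeros are almost on a line, and Kidwai--Tahar \cite{KT} compute BPS structures in low degree. This paper deals with the classical Hitchin bases, of closed curves, in every ADE type.

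\subsection{The main theorem}
Fix the Dynkin diagram and a genus $g\ge2$. Let $\B$ be the bundle of Hitchin bases over Teichm\"uller space. Let $\B^\circ\subset\B$ be the dense open subset where the discriminant has simple zeros, that is, where the cameral cover is smooth. To a base point of $\B^\circ$ we associate a triangulated category $\D$, proper over $\CC(\!(q)\!)$ (Definition~\ref{def:D}). It is the generic fibre of the deformation that fills in a puncture of $C$. As in \cite{Q}, matching arcs between decorations give spherical objects (Proposition~\ref{pp:sph}).

\begin{thm}
There is a holomorphic map $b\mapsto\sigma_b$ from the universal cover of $\B^\circ$ to $\Stab\D$ such that the central charge of $\sigma_b$ is the period
\[
Z_b(X)=\int_{[X]}\lambda_b .
\]
Moreover, there is a constant $c>0$, depending only on the Dynkin diagram, such that $|Z_b(X)|\ge c\,\|[X]\|_b$ for all $\sigma_b$-semistable $X$. Here $\|\gamma\|_b$ is the infimum of the masses of networks on $C$ in the class $\gamma$.
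\end{thm}

\begin{cor}
For $\mathrm{SL}_N$, the period map lifts to $\Stab\D$ on the universal cover of the locus of all smooth spectral curves $y^N+\phi_2y^{N-2}+\dots+\phi_N=0$.
\end{cor}

In particular, holomorphic $N$-differentials with simple zeros define stability conditions. We do not identify $\D$ with the symplectic Fukaya category of the threefold, and we do not prove equivariance under monodromy; see \S\ref{sec:further}.

\subsection{The method}
We puncture $C$ at the vertices of a very fine Delaunay triangulation and construct a stability condition on the punctured surface directly. Each edge constrains the phases of the objects crossing it. These constraints give two t-structures that enclose the one we want. The punctures are then filled in by semistable reduction. Table~\ref{table} lists the main correspondences.

\begin{table}[ht]
\caption{Geometry and categories}\label{table}
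\begin{tabular}{ll}
Geometric side&Categorical side\\\hline
Edges of a fine triangulation&Approximate t-structures\\
Orthogonality of the dual graph&Support property\\
Level sets of $\im\int\lambda$&A section with projective stalks\\
Filling in a puncture&Passing to a generic fibre\\
Moving a network across a puncture&Langton modification\\\hline
\end{tabular}
\end{table}

Several ingredients are borrowed. The transfer of stability conditions along a deformation appears in \cite{H}, and belongs to the non-archimedean picture of \cite{HKS,HKKP}. Our transfer argument is Langton's \cite{L} (cf.\ \cite{BLM}). The description of induced sections by spirals is due to Christ \cite{C3}. The local model for filling in a puncture was suggested by Lekili--Segal \cite{LS}, and gluing along a circle follows Pascaleff--Sibilla \cite{PS}. Delaunay triangulations are perturbed in the manner of \cite{BDG}.

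\section{Preliminaries}
The ground field is $\kk=\CC$, and categories are $\kk$-linear stable $\infty$-categories. We write $X\in A*B$ if there is a triangle $A\to X\to B$.

\subsection{Stability conditions}
A stability condition $\sigma=(Z,\PP)$ is always taken with respect to a class map to a lattice, and is required to have the support property: $|\gamma|\le C_0|Z(\gamma)|$ for all semistable classes $\gamma$. Write $\varphi^\pm$ for the extreme phases and $m$ for the mass. We use three facts.
\begin{itemize}
\item The map $\sigma\mapsto Z$ sends a neighbourhood of $\sigma$ homeomorphically onto a ball, whose radius depends only on $C_0$ (\cite[Theorem~7.1]{B1}, \cite{Ba}).
\item Two stability conditions with the same central charge, whose slicings are at distance less than $1$, are equal (\cite[Lemma~6.4]{B1}).
\item If $X\in A*B$, then $m(X)\le m(A)+m(B)$ (\cite{I}).
\end{itemize}

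\subsection{The 2-Calabi--Yau categories}
Let $\Pi$ be the derived preprojective algebra of the Dynkin diagram and put $\E=D(\Pi)$. The algebra $\Pi$ is smooth and non-positively graded, and each $H^n\Pi$ is finite-dimensional. An object of $\E$ is \emph{finite} if its total cohomology is finite-dimensional, and \emph{locally finite} if this holds in each degree. The Grothendieck group of the finite objects is the root lattice $\mathsf N$, and $\hh=\Hom(\mathsf N,\CC)$. The twist along a spherical object $S$ is $\phi_S(Y)=\Cone(\Hom^\bullet(S,Y)\otimes S\to Y)$, so that $\phi_S(S)=S[-1]$.

By \cite{B2}, a component $\Stab^\circ$ of the stability space of the finite objects is a regular covering of $\hh^{\rm reg}/W$. Its monodromy is the action of the braid group $\Br$ by spherical twists. For $\sigma\in\Stab^\circ$ the stable classes are roots, and each heart $\PP(\theta,\theta+1]$ is a $\Br$-translate of $\operatorname{mod}H^0\Pi$. So the heart extends to a non-degenerate t-structure on $\E$, in whose heart the finite objects form a Serre subcategory. This gives a meaning to inequalities such as $Y>\theta$ and $Y\le\theta$ for all $Y\in\E$. The words \emph{bounded above} and \emph{bounded below} always refer to phases.

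Write $\tau-\sigma\in J$ if $\PP_\sigma(\varphi)\subset\PP_\tau(\varphi+J)$ for all $\varphi$, and $\tau\ge\sigma$ when $J=[0,\infty)$.

\begin{lemma}\label{lem:comp}
Suppose that the ratios $Z_\tau(\alpha)/Z_\sigma(\alpha)$, for all roots $\alpha$, have arguments in $[\pi a,\pi a']$ with $a'-a<1$. Suppose that $\tau$ is reached from $\sigma$ by rotating $Z_\sigma$ through such an angle and then following a straight path. Then $\tau-\sigma\in[a,a']$. If all the ratios are within $|u|/10$ of a number $u$, then $|u|m_\sigma/2\le m_\tau\le2|u|m_\sigma$.
\end{lemma}
\begin{proof}
Along a path, $\pi\varphi^\pm(Y)$ is a continuous selection from the arguments of the $Z(\alpha)$. These arguments do not decrease on the straight path from $e^{\pi ia}Z_\sigma$, and do not increase on the one from $e^{\pi ia'}Z_\sigma$. Similarly, $m(Y)$ is a continuous selection from the non-negative integer combinations of the $|Z(\alpha)|$.
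\end{proof}

\begin{lemma}\label{lem:centre}
Let $z\in\Br$ be the full twist, so that $z[2]$ acts trivially on $\Stab^\circ$. Then $(z[2])^2\cong\operatorname{id}_\E$.
\end{lemma}
\begin{proof}
By Koszul duality we may work with the zigzag algebra. The twists come from complexes of graded bimodules, which are defined and invertible over $\ZZ$ (cf.\ \cite{HK}). The complex of $z$ sends each indecomposable projective to a shift of itself. So it is a shift of the bimodule of a graded automorphism $\nu$ fixing the vertices. As the diagram is a tree, $\nu$ is determined up to inner automorphisms by the scalar by which it acts in degree two. The degree two part is central, and $z$ acts on the centre over $\ZZ$. Hence the scalar is $\pm1$. Squaring removes this sign and all Koszul signs.
\end{proof}

\subsection{Periods}
Let $b=(C,\lambda)\in\B^\circ$. The \emph{decorations} $\Tri\subset C$ are the zeros of the discriminant. In a coordinate $z$ centred at a decoration, each root $\alpha$ satisfies
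\begin{equation}\label{eq:local}
\alpha(\lambda)=c_\alpha z^{r-1}\big(1+O(|z|^{1/2})\big)\,dz,\qquad c_\alpha\ne0,
\end{equation}
where $r=3/2$ for one pair of opposite roots and $r=1$ for the others.

The form $\lambda$ is single-valued on the cameral cover $\widetilde C$. For a finite set $V\subset C-\Tri$, with preimage $\widetilde V$, consider the coinvariants $H_1(\widetilde C,\widetilde V;\mathsf N_\RR)_W$. Its elements are represented by \emph{networks} $\sum a_i\,s_i\otimes\alpha_i$, where $a_i\in\RR$, the $s_i$ are paths and the $\alpha_i$ are roots. The mass of such a network is $\sum|a_i|\int_{s_i}|\alpha_i(\lambda)|$. The infimum $\|\cdot\|_b$ of the mass is a norm, since each cohomology class is represented by a closed form vanishing near the ramification points.

Let $\Lambda(V)$ be the lattice of classes of integral networks and put $\Lambda=\Lambda(\emptyset)$. Integration of $\lambda$ defines $Z_b\colon\Lambda(V)\to\CC$. For $V\subset V'$ the map $\Lambda(V)\to\Lambda(V')$ is an isometric embedding compatible with $Z_b$.

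\section{Categories of decorated closed surfaces}

\subsection{The schober}\label{sec:schober}
A non-zero tangent vector $v$ of $C-\Tri$ gives a point $\lambda(v)\in\hh^{\rm reg}/W$. Choose a vector field on $C$ whose only zero is a decoration. It gives a homomorphism from the free group $\pi_1(C-\Tri)$ to $\Br$, and hence a local system of categories with stalk $\E$. Extend this to all tangent lines, letting a half turn act by the shift. Each stalk carries a stability condition $\sigma_v$ with central charge $\lambda(v)$. Transport along an anticlockwise rotation of $v$ by $\pi\psi$ raises phases by $\psi$.

By \eqref{eq:local}, the monodromy around a decoration, in the framing $\partial_z$, is the twist along a spherical object $S$, the \emph{vanishing cycle}. At the zero of the vector field this uses Lemma~\ref{lem:centre}, the index $2-2g$ being even. These data form a perverse schober \cite{KS}. Along a path in $\B^\circ$ we keep the schober fixed, and continue the $\sigma_v$ by lifting their central charges.

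Let $V\subset C-\Tri$ be finite and non-empty. A \emph{cellulation} is a system of disjoint arcs (\emph{edges}) with endpoints in $V$, cutting $C$ into polygons (\emph{faces}) with at most one decoration each. An edge $e$ has a category $\E_e\simeq\E$, defined by its tangent lines. Let $\Omega$ be a face with sides $e_1,\dots,e_n$ in anticlockwise order, and identify the $\E_{e_i}$ by following the boundary. An object on $\Omega$ is a complex $U\in D(\kk)$, which must be zero if $\Omega$ is undecorated, together with a filtration
\begin{equation}\label{eq:face}
U\otimes S\in L_n*\dots*L_1 .
\end{equation}
Its restriction to $e_i$ is $L_i$. The category $\C(V)$ of \emph{sections} is the limit of this diagram over the dual graph. Write $L_e(X)$ and $X_\Omega$ for the stalks of a section $X$. We use the following standard facts (\cite{C1}, \cite{C2}, \cite[\S4]{CHQ}).

\begin{enumerate}[label=(S\arabic*)]
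\item Sections are invariant under contraction of the dual graph. Thus $\C(V)$ does not depend on the cellulation, and $L_e$ depends only on the isotopy class of $e$.
\item Let $c$ be a corner of a face with at least two sides. Let $e,e'$ be its sides in clockwise order about its vertex, and identify $\E_e$ with $\E_{e'}$ by rotating through $c$. The left adjoint $c_!$ of restriction to $e$ is also right adjoint to restriction to $e'$. The \emph{corner object} $c_!Y$ restricts to $Y$ on $e$ and $e'$, and to zero on the other sides.
\end{enumerate}
We only use faces with at least two sides. By (S2) there are \emph{corner maps} $L_e\to L_{e'}$. In an undecorated triangle they form an exact triangle.

By \eqref{eq:face}, an object on a face is zero, finite, locally finite or bounded as soon as its restrictions are. The objects with $U=0$ are generated by the first $n-1$ corners. The last corner object with coefficient $S$ has $U\cong\Hom^\bullet(S,S)^\vee$. Hence the finite corner objects generate the finite objects on a face up to summands, and span their Grothendieck group rationally.

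We shall always work with a \emph{grading}. This is a regular covering of $C-V$, whose group $\Xi\cong\ZZ^{|V|-1}$ is generated by the monodromies $\xi_p$ around the points $p\in V$. Since $\sum\xi_p=0$, any two $\xi_p$ are independent when $|V|\ge3$. From now on sections, edges and faces live on the covering. The \emph{total} stalk at $e$ is the direct sum of the stalks over the $\Xi$-orbit of $e$.

\subsection{Spirals}
List the edges at a vertex $p$ in clockwise order as $e_j$, $j\in\ZZ$, and identify their categories by rotation. The \emph{spiral} with coefficient $Y$ starting at $e_0$ consists of the corner objects $c_!Y$ between $e_j$ and $e_{j+1}$ for $j\ge0$. Similarly, a local system $\Theta$ on the link of $p$ gives a section $\Sp_p\Theta$, using all corners at $p$. Put
\[
\Theta_p(X)=\colim_j L_{e_j}(X),\qquad
K_e(X)=\Cone\big(L_e(X)\to\Theta_p(X)\oplus\Theta_{p'}(X)\big),
\]
where $p,p'$ are the ends of $e$. Call $X$ \emph{complete at $p$} if $\lim_{j\to-\infty}L_{e_j}(X)=0$. This holds if the total stalks of $X$ are bounded above, since a full turn shifts phases by $2$.

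\begin{lemma}[cf.\ \cite{C3}]\label{lem:spiral}\leavevmode
\numbers
\item The left adjoint $\ind_\Omega$ of restriction to $\Omega$ attaches a spiral to each side of $\Omega$. The left adjoint $Y\mapsto e\otimes Y$ of $L_e$ consists of the two spirals starting at $e$.
\item $\Theta_p$ is left adjoint to $\Sp_p$. A section $X$ is complete at $p$ if and only if $\Hom^\bullet(\Sp_p\Theta,X)=0$ for all $\Theta$.
\item If $|V|\ge2$, then $K_e$ is left adjoint to $e\otimes-$.
\ends
\end{lemma}
\begin{proof}
Morphisms of sections are limits of morphisms of stalks. By (S2),
\[
\Hom^\bullet(c_!Y,X_\Omega)=\Hom^\bullet(Y,L_{e_j}X),\qquad
\Hom^\bullet(X_\Omega,c_!Y)=\Hom^\bullet(L_{e_{j+1}}X,Y).
\]
The limit of the first complexes along a spiral is its initial term. Along a whole link it is computed from $\lim_{j\to-\infty}L_{e_j}X$. The limit of the second complexes is in both cases computed from $\Theta_p(X)$. This gives the three statements. In $3^\circ$ the links are lines, so only finitely many corners contribute to each stalk.
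\end{proof}

In particular, $K_e(X)$ is the stalk at $e$ of the section
\[
K(X)=\Cone\Big(X\to\bigoplus_p\Sp_p\Theta_p(X)\Big),
\]
which does not depend on the cellulation.

\subsection{Sections of finite type}
The full turns about the two ends of $e$ act on the cohomology of the total stalk at $e$ by operators $x_1,x_2$ of degree $2$. We have $x_1x_2=x_2x_1=0$. Indeed, consecutive corner maps of a face with at least three sides compose to zero, and intervening bigons only insert a natural transformation.

Let $\F(V)$ be the thick subcategory of sections for which these cohomologies are finitely generated over $\kk[x_1,x_2]/(x_1x_2)$. The total stalk of $K(X)[-1]$ is the local cohomology with respect to $(x_1,x_2)$. So $X\in\F(V)$ if and only if the total stalks of $X$ and $K(X)$ are locally finite, the former bounded above and the latter bounded below. This condition is independent of the cellulation. Call $X$ \emph{finite} if its total stalks are finite. For $X\in\F(V)$ this means that all $\Theta_p(X)$ vanish.

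\begin{lemma}\label{lem:gen}
Suppose that $|V|\ge3$ and that each face has distinct vertices in $C$. Then each $X\in\F(V)$ consists of finite objects on finitely many faces, with finitely many disjoint spirals attached. As a triangulated category, $\F(V)$ is generated by the $\ind_\Omega(x)$ with $x$ finite.
\end{lemma}
\begin{proof}
The total $\Theta_p(X)$ are periodic and locally finite. So each $\Theta_p(X)$ is finite, and almost all vanish. Apart from a finite-dimensional piece, the cohomology of the total stalk is the part of the total $\Theta_p\oplus\Theta_{p'}$ in large degrees. Two vertices share only finitely many faces, because their monodromies are independent. Hence, outside a finite set $\Gamma$ of faces, $X$ is a union of disjoint spirals. By the proof of Lemma~\ref{lem:spiral}, $X$ is the cone of
$\bigoplus e\otimes L_e(X)\to\bigoplus_{\Omega\in\Gamma}\ind_\Omega(X_\Omega)$,
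where $e$ runs over the edges between faces of $\Gamma$.
\end{proof}

The classes of the stalks of a finite section form a closed network on the dual graph, and so define $[X]\in\Lambda$. In the setting of Lemma~\ref{lem:gen} we define $[X]\in\Lambda(V)$ for every $X\in\F(V)$, by cutting off each spiral and joining its end to its vertex. This is additive and invariant under contraction, and $[e\otimes Y]=e\otimes[Y]$.

\subsection{Filling in a puncture}
Let $R=\kk[q]$. Let $I$ be the path algebra of the oriented $2$-cycle. It is an $R$-algebra, with $q$ acting as the sum of the two cycles of length two. An $I$-module in $\E$ is a diagram $M_0\rightleftarrows M_1$ with both composites equal to $q$. We place this category on a bigon, with restrictions $M_0$ and $M_1$, and call it a \emph{$q$-bigon}. It satisfies (S2) over $R$: in a corner object one arrow is the identity. After inverting $q$ it is an undecorated bigon. There is also a graded version, in which $q$ and one of the arrows have weight $1$.

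Now put a vertex $p$ inside a bigon and join it to both corners.

\begin{lemma}\label{lem:koszul}
The category of $I/q$-modules in $\E$ is equivalent to the category of sections on this punctured bigon that are complete at $p$, compatibly with restriction to the two sides. The reduction of an $I$-module has $\Theta_p=0$. In the graded version the sections live on a $\ZZ$-covering with monodromy $\pm1$ around $p$.
\end{lemma}
\begin{proof}
A section is determined by its stalks on the two inner edges and the two corner maps at $p$. So it is a module over the path algebra $A$ of a $2$-cycle of total degree $2$. Restriction to a side is the fibre of a corner map, up to shift. Hence the two restrictions are corepresented by shifts of the simple $A$-modules. These are perfect, and their derived endomorphism algebra is $I/q$. Therefore restriction is a localization onto $I/q$-modules. Its kernel consists of the sections $\Sp_p\Theta$, so its right adjoint has the stated image.

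For the reduction of an $I$-module $M$, the inner stalks are shifts of $\Hom^\bullet_I(\kk,M)$, for the two simple modules $\kk$. The full turn acts through $\Ext^2_I(\kk,\kk)=0$.
\end{proof}

\subsection{The category of the closed surface}\label{sec:closed}
A $q$-bigon needs vertices at its corners, so the last puncture cannot be filled in directly. Fix $p\in C-\Tri$ and a non-separating simple closed curve $\gamma$ avoiding $\Tri$ and $p$. Cut $C$ along $\gamma$ and regard the two new ends as vertices $p_\pm$ of a surface $C'$. Both functors $\Theta_{p_\pm}$ take values in the category $\operatorname{Loc}(\gamma)$ of sections along $\gamma$. No grading is used here.

\begin{lemma}\label{lem:cut}
$\C(\{p\})$ is the equalizer of $\Theta_{p_+}$ and $\Theta_{p_-}$ on the category of sections on $C'$ with vertices $p,p_+,p_-$. This equivalence respects $\Theta_p$ and completeness at $p$.
\end{lemma}
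\begin{proof}
Choose loops $\ell_\pm$ at $p$ that bound an undecorated annulus around $\gamma$. Divide it into two triangles. Its category $\hua N$ of sections consists of twisted Kronecker modules, and the restrictions to $\ell_\pm$ are the cones of the two arrows. Let $\hua N_\pm$ be the subcategory of sections vanishing on $\ell_\mp$. It is the category of the self-folded triangle of $C'$ with outer side $\ell_\pm$, and $\hua N_+\cap\hua N_-=\operatorname{Loc}(\gamma)$.

Both subcategories are closed under limits and colimits. The kernel of the localization $\hua N\to\hua N_\pm$ is generated by the modules with one arrow zero and the other invertible, and it lies in $\hua N_\mp$. So the two kernels are mutually orthogonal, and
\[
\hua N\simeq\hua N_+\times_{\operatorname{Loc}(\gamma)}\hua N_-,
\]
compatibly with restriction to $\ell_\pm$. (This is Zariski descent for a twisted $\mathbb P^1$.) Now glue back the rest of the surface. The parts of $\Sp_p\Theta$ inside the annulus lie in the two kernels, so the equivalence preserves $\Sp_p$. Apply Lemma~\ref{lem:spiral}.
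\end{proof}

Choose a cellulation of $C'$ with vertices $p_\pm$ in which $p$ lies in an undecorated bigon. Extend scalars to $R$ and make that face a $q$-bigon. Let $\LL$ be the equalizer of $\Theta_{p_\pm}$ on the resulting category of sections. It is presentable and $R$-linear. By Lemmas~\ref{lem:koszul} and~\ref{lem:cut}, $\LL\otimes_R\kk$ is the subcategory of $\C(\{p\})$ of sections complete at $p$. Write $X_0$ for the reduction of $X\in\LL$.

\begin{definition}\label{def:D}
The objects of $\D$ are the $q$-adically complete $X\in\LL$ such that $X_0$ is finite. The morphisms are $\Hom_\LL(X,Y)[q^{-1}]$. The class of $X$ is $[X_0]\in\Lambda$.
\end{definition}

The complex $\Hom^\bullet_\LL(X,Y)$ is complete and has finite-dimensional reduction. So it is perfect over $\kk[\![q]\!]$, and $\D$ is proper over $\kk(\!(q)\!)$. The class is an invariant of objects of $\D$, as we will see from Proposition~\ref{pp:langton}. Our results hold for every choice made above.

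A simple arc between two decorations is \emph{matching} if the two vanishing cycles agree along it, up to shift. In type $A_1$ every such arc is matching.

\begin{proposition}\label{pp:sph}
A matching arc $\eta$, with vanishing cycle $S$, gives an object of $\D$ of class $\eta\otimes[S]$, whose endomorphism algebra is the cohomology of the $3$-sphere.
\end{proposition}
\begin{proof}
Choose a dual graph containing $\eta$. Take the section with stalk $S$ along $\eta$ and one-dimensional $U$ at both ends. Its endomorphism complex is $\fib(\kk\oplus\kk\to\Hom^\bullet(S,S))=\kk\oplus\kk[-3]$. The obstructions to lifting it over $R/q^n$ lie in $\Ext^2=0$. Take the limit of the lifts.
\end{proof}

\section{Triangulations of decorated closed surfaces}

\subsection{Admissibility}
A \emph{triangulation} $\TT$ is a cellulation by undecorated triangles and decorated $d$-gons, each with distinct vertices, such that every edge is a side of a triangle. We also choose a \emph{centre} for each face, which is the decoration if there is one. The centre of a triangle may lie slightly outside it. The \emph{dual edge} $e^*$ joins the centres on the two sides of $e$, and is oriented by turning $e$ anticlockwise. A corner $c$ also denotes the segment from its vertex to the centre. In a decorated face we call these segments \emph{radii}.

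For each of these paths $s$ put $Z_s=\int_s\lambda$. On our edges and corner segments, each $\alpha(\lambda)$ will have almost constant argument. So there is a stability condition $\sigma_s$ with central charge $Z_s$, obtained by a straight path from $\sigma_v$ for any $v$ tangent to $s$. Write $m_s$ for its mass.

\begin{definition}
Given $\delta,\varepsilon>0$, the triangulation is \emph{admissible} if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item At each corner, with sides $e,e'$ in clockwise order, $\sigma_e-\sigma_{e'}\in(0,1)$. The same holds in the triangles into which the radii divide a decorated face. Transporting a radius once anticlockwise around its decoration raises phases by at least $1$.
\item At each corner $c$, both $\sigma_e-\sigma_c$ and $\sigma_c-\sigma_{e'}$ are at most $\frac12-\kappa$. Here $\kappa=\frac1{10}$ in a triangle and $\kappa=\frac1{2d}$ in a decorated face. The masses attached to the sides and corners of a triangle agree up to a factor $20$.
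\item For each edge $e$ and root $\alpha$, the ratio $Z_{e^*}(\alpha)/Z_e(\alpha)$ is within $\varepsilon$ of $iw$ for some real $w\ge\delta$. Moreover $\int_{e^*}|\alpha(\lambda)|\le d\,|Z_e(\alpha)|$, and $\int_c|\alpha(\lambda)|\le2|Z_c(\alpha)|$ for each corner $c$.
\item For each $\theta\in\RR$, at most one side $e$ of any triangle has a $\sigma_e$-stable object with phase within $\delta$ of $\theta$.
\end{enumerate}
\end{definition}

\subsection{Existence and refinement}
Suppose that the cameral covers of $b$ and $b'$ are identified by an equivariant homeomorphism which is smooth away from the ramification. Call $b'$ \emph{$\varepsilon_1$-close} to $b$ if $|\alpha(\lambda')(v)/\alpha(\lambda)(v)-1|\le\varepsilon_1$ for all roots $\alpha$ and all non-zero tangent vectors $v$ over $C-\Tri$.

\begin{lemma}\label{lem:tri}
There are constants $\delta,\varepsilon,d,\varepsilon_1$, depending only on the Dynkin diagram and with $\varepsilon/\delta^2$ as small as we wish, such that the following hold.
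\numbers
\item Each $b\in\B^\circ$ has a triangulation, with any prescribed vertex, which is admissible for all $b'$ that are $\varepsilon_1$-close to $b$.
\item Let $\TT$ be this triangulation and let $b'$ be $\varepsilon_1$-close to $b$. Then the triangulation $\TT'$ of $1^\circ$ for $b'$ can be chosen to contain the vertices of $\TT$ and to have the following property. For each edge $e$ of $\TT$, the functor $L_e$ on sections for $\TT'$ is an iterated extension of functors $L_f$, for edges $f$ of $\TT'$ with $\sigma_f-\sigma_e\in[-\frac12+\delta,\frac12-\delta]$.
\ends
\end{lemma}
\begin{proof}
The constants are chosen in the order listed.

\emph{The metric.} Remove a disc $|z|<\rho$ around each decoration. Choose a conformal metric on the rest which equals $\frac d{2\pi}|dz/z|$ near the boundary. We require each ball of radius $100$ to have a holomorphic coordinate $w$ in which the boundary is straight, the metric is $|dw|$, and each $\alpha(\lambda)$ is a constant multiple of $dw$. The last two conditions are to hold up to a relative $C^2$-error much smaller than $\varepsilon$.

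By \eqref{eq:local} this is possible when $d$ is large. Take a metric equal to $|dz/z|$ near $\Tri$ and multiply it by a large factor. Then let the factor decrease slowly to $d/2\pi$ along the cylindrical ends. The factor may be arbitrarily large on a given compact set, and $\rho$ may be arbitrarily small.

\emph{The vertices.} Take the prescribed vertices and $d$ equally spaced points on each boundary circle. Extend them to a maximal $1$-separated set. Move each added point in turn, by less than $1/100$, so that the following hold with a margin $\delta_0$ for nearby tuples containing an added point:
\begin{itemize}
\item no four points lie on a circle;
\item no angle formed by three points equals $\arg(\alpha(\lambda)/\beta(\lambda))$ modulo $\pi$, for any roots $\alpha,\beta$;
\item in case $2^\circ$, no two points span a line perpendicular to a nearby edge of $\TT$.
\end{itemize}
Each point has to avoid small neighbourhoods of a bounded number of lines and circles. So $\delta_0$ can be chosen to depend only on the number of roots. Take $\delta\ll\delta_0$.

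Since $\varepsilon\ll\delta$, the Delaunay triangulations in the different coordinates agree, and they glue. The boundary segments are Delaunay edges. We use geodesic edges, take circumcentres as centres, and put back the discs as decorated faces.

\emph{Admissibility.} Sides have length at least $0.97$ and circumradii are at most $1.02$. So all angles of triangles lie between $28^\circ$ and $124^\circ$. Dual edges are almost perpendicular to edges, and the first margin bounds their lengths below. With Lemma~\ref{lem:comp} this gives (A1)--(A3) outside the discs. The second margin gives (A4), since stable classes are roots.

Consider a disc, and ignore the error in \eqref{eq:local}, which tends to zero with $\rho$. A primitive of $\alpha(\lambda)$ sends the decoration to the centre of a circle, and consecutive vertices to points of that circle at angular distance $2\pi r/d$. So a side makes an angle $\frac\pi2-\frac{\pi r}d$ with the adjacent radii, and is perpendicular to the ray through its midpoint. This gives (A1)--(A3) in the discs. All inequalities hold with margins depending only on the constants, which provides $\varepsilon_1$.

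\emph{Refinement.} At the scale of $\TT'$, an edge $e$ of $\TT$ is almost straight, and we may assume it is in general position. It runs through a sequence of Voronoi cells. By the third margin it crosses their walls at angles at least $\delta_0/2$. Join $e$ to the vertex of an intermediate cell, inside that cell. This splits $e$ into two arcs that bound an undecorated triangle with $e$, as in \cite[\S3.4]{Q}. So $L_e$ is an extension of their stalks.

Repeating this, we split $e$ into arcs isotopic to the edges $f$ dual to the walls crossed. Each isotopy can be kept transverse to the wall. Hence $\E_e$ and $\E_f$ are identified by rotating through the acute angle between $e$ and $f$. Along $e$ the argument of $\alpha(\lambda')$ is within $O(\varepsilon)$ of that of $Z_e(\alpha)$. Lemma~\ref{lem:comp} now gives the bound.
\end{proof}

\section{From triangulations to stability conditions}\label{sec:static}
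Fix an admissible triangulation $\TT$ with vertex set $V$, and a grading. Write $\F=\F(V)$ and $Z=Z_b$. Phases in $\E_e$ are taken with respect to $\sigma_e$.

\subsection{Positivity}
For $\varphi\in\RR$ put
\[
\A_\varphi=\{X\in\F\mid L_e(X)\le\varphi\le K_e(X)\text{ for all edges }e\}.
\]

\begin{proposition}\label{pp:pos}
There are constants $c,c'>0$, where $c$ depends only on the Dynkin diagram, such that every non-zero $X\in\A_\varphi$ satisfies
\[
\re\big(e^{-\pi i\varphi}Z(X)\big)\ge\max\{c\,\|[X]\|_b,\;c'\}.
\]
\end{proposition}
\begin{proof}
We may assume $\varphi=0$. Let $\Theta_{p,e}$ be the truncation of $\Theta_p(X)$ to $\sigma_e$-phases $\le0$. For an edge $e$ with ends $p,p'$, and a corner $c$ at $p$ with sides $e,e'$ in clockwise order, put
\[
M_e=\fib\big(L_e(X)\to\Theta_{p,e}\oplus\Theta_{p',e}\big),\qquad
Y_c=\fib\big(\Theta_{p,e'}\to\Theta_{p,e}\big).
\]
By Lemma~\ref{lem:gen} these objects are finite, and almost all are zero. If all are zero, then $X=0$. We have
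\begin{equation}\label{eq:class}
[X]=\sum_e e^*\otimes[M_e]+\sum_c c\otimes[Y_c].
\end{equation}
Indeed, altering the class of one $\Theta_{p,e}$ changes the right hand side by a multiple of the boundary of the triangle spanned by $p$ and $e^*$. So we may replace $\Theta_{p,e_j}$ by $\Theta_p$ for $j\ge j_0$ and by zero for $j<j_0$. For large $j_0$ this gives the definition of $[X]$.

Since $L_e(X)\le0\le K_e(X)$, the phases of $M_e$ lie in $[-1,0]$. By (A3), a stable factor $Y$ of $M_e$ of phase $-\psi$ satisfies
\[
\re Z_{e^*}(Y)\ge(\delta\sin\pi\psi-\varepsilon)\,|Z_e(Y)|.
\]
Call $e$ \emph{bad} if $\sigma_e$ has a stable phase within $\delta$ of $0$, and \emph{good} otherwise. Then $\re Z_{e^*}(M_e)$ is at least $\delta^2m_e(M_e)$ for good $e$, and at least $-\varepsilon\, m_e(M_e)$ for bad $e$.

The object $Y_c$ is $>0$ for $\sigma_e$ and $\le0$ for $\sigma_{e'}$. By (A2), $\re Z_c(Y_c)\ge\sin(\pi\kappa)\,m_c(Y_c)$.

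Let $e$ be a bad side of a triangle $\Omega$. By (A4) the other two sides $f,f'$ are good. Consider the fibre of the natural map $X_\Omega\to\bigoplus_c c_!\Theta_{p,e'}$, where $c$ runs over the three corners. Each restriction of this fibre is an extension of the corresponding $M$ and one object $Y_c[-1]$. The three restrictions form an exact triangle. So the triangle inequality for mass gives
\[
m_e(M_e)\le20\Big(m_f(M_f)+m_{f'}(M_{f'})+\sum_c m_c(Y_c)\Big).
\]
As $\varepsilon\ll\delta^2$, the negative contributions of the bad edges are absorbed. Thus $\re Z(X)$ is at least a constant multiple of $\sum m_e(M_e)+\sum m_c(Y_c)$. This sum bounds $\|[X]\|_b/d$, by \eqref{eq:class} and (A3). For $X\ne0$ it is at least the minimum of finitely many numbers $|Z_s(\alpha)|$.
\end{proof}

\subsection{Two t-structures}
Call $\theta$ \emph{critical} if it is a stable phase for some edge or radius, and \emph{regular} otherwise. The critical values form a discrete set. Let $\theta$ be regular. Let $\U_\theta\subset\C(V)$ be the closure under colimits and extensions of the objects $e\otimes Y$ with $Y>\theta$. Put
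\[
\V_\theta=\{X\mid K_e(X)>\theta\text{ for all }e\},\qquad\text{and note that}\qquad
\U_\theta^\perp=\{X\mid L_e(X)\le\theta\text{ for all }e\}.
\]
Both $\U_\theta$ and $\V_\theta$ are aisles of t-structures, by \cite[Proposition~1.4.4.11]{Lu}. By (A1), phases decrease along a spiral. So $e\otimes Y\in\U_\theta^\perp$ when $Y\le\theta$, and Lemma~\ref{lem:spiral}, $3^\circ$, gives $\U_\theta\subset\V_\theta$.

\begin{lemma}\label{lem:t}
Both t-structures restrict to $\F$.
\end{lemma}
\begin{proof}
Let $A\to X\to B$ be a truncation triangle, with $X\in\F$. In both cases $A\in\V_\theta$ and $B\in\U_\theta^\perp$. We use total stalks, and cohomology with respect to the heart $\PP_e(\theta-1,\theta]$.

As $L_e(B)[-1]\le\theta-1$, the cohomology of $L_e(A)$ in phases $>\theta-1$ embeds in that of $L_e(X)$. So it is finite. As $K_e(A)>\theta$, the part of $\Theta_p(A)$ in phases $(\theta-1,\theta]$ is a quotient of the same part of $L_e(A)$. By (A1), these windows cover all phases when $e$ turns around $p$. So $\Theta_p(A)$ is locally finite. The triangle defining $K_e$ now shows that $L_e(A)$ and $K_e(A)$ are locally finite. The first is bounded above and the second is bounded below.
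\end{proof}

We keep the notation $\U_\theta,\V_\theta$ for the aisles in $\F$. Call regular values $\theta\le\theta'$ \emph{adjacent} if $\theta'-\theta<\frac12$ and $[\theta,\theta']$ contains at most one critical value. Let $\varphi$ be that value, or any point of $[\theta,\theta']$ if there is none. Then
\begin{equation}\label{eq:adj}
\V_\theta\cap\U_{\theta'}^\perp=\A_\varphi,\qquad\V_\theta[1]\subset\U_{\theta'}.
\end{equation}
The equality is clear. For the inclusion, let $B\in\U_{\theta'}^\perp$ be the truncation of an object of $\V_\theta[1]$. Then $B\in\V_\theta[1]$, so both $B$ and $B[-1]$ lie in $\A_\varphi$. By Proposition~\ref{pp:pos}, $B=0$.

It follows that both t-structures on $\F$ are bounded. Moreover, the heart $\hua H_\theta$ of $\V_\theta$ has the torsion pair $(\U_\theta\cap\hua H_\theta,\A_\theta)$. Put $h_\theta=\im(e^{-\pi i\theta}Z)$. The next statement is the key step, and its proof occupies \S\ref{sec:key}.

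\begin{proposition}\label{pp:key}
For regular $\theta$, we have $h_\theta\ge0$ on $\U_\theta\cap\hua H_\theta$.
\end{proposition}

\subsection{The slicing}

\begin{theorem}\label{thm:static}
There is a $\Xi$-invariant stability condition $\sigma_\TT=(Z,\PP)$ on $\F$ with $\PP(\varphi)\subset\A_\varphi$ for all $\varphi$. It satisfies $\U_\theta\subset\PP(>\theta)\subset\V_\theta$ for regular $\theta$.
\end{theorem}
\begin{proof}
\emph{Step 1: a tilt.} Let $\theta$ be regular. Let $\hua G_\theta$ consist of the objects of $\A_\theta$ all of whose subobjects in $\hua H_\theta$ have $h_\theta\le0$. Let $\hua T_\theta$ be its left orthogonal in $\hua H_\theta$.

Call a subobject $X_1$ of $X\in\hua H_\theta$ \emph{saturated} if $X/X_1\in\A_\theta$. Modulo the torsion part of $X$, both $X_1$ and $X/X_1$ lie in $\A_\theta$. So saturated subobjects have only finitely many classes, by Proposition~\ref{pp:pos}. By Proposition~\ref{pp:key}, saturating a subobject does not decrease $h_\theta$. Hence $h_\theta$ attains its maximum over all subobjects at a saturated one. Among the saturated maximizers choose $X_1$ with least $\re(e^{-\pi i\theta}Z)$.

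Then $X/X_1\in\hua G_\theta$. If $X_1$ had a non-zero quotient in $\hua G_\theta$, the kernel would be a saturated maximizer with smaller real part. So $X_1\in\hua T_\theta$, and $(\hua T_\theta,\hua G_\theta)$ is a torsion pair. For $X\in\hua T_\theta$ we get $X=X_1$, so $h_\theta(X)\ge0$.

Let $\PP(>\theta)=\V_\theta[1]*\hua T_\theta$ be the tilted aisle and let $\PP(\le\theta)$ be its right orthogonal. This aisle lies between $\U_\theta$ and $\V_\theta$, and $h_\theta\ge0$ on its heart. Clearly $\PP(>\theta+1)=\PP(>\theta)[1]$.

\emph{Step 2: monotonicity.} We show that $\PP(>\theta')\subset\PP(>\theta)$ for adjacent $\theta<\theta'$. Since $\U_{\theta'}\subset\U_\theta$, it suffices to treat $X\in\hua T_{\theta'}\cap\A_{\theta'}$. Truncate $X$ with respect to $\PP(>\theta)$, and then truncate the first term with respect to $\V_{\theta'}$:
\[
X_1\to X\to X',\qquad X_2\to X_1\to X_3 .
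\]
As $X'\in\V_\theta$, we have $X'\in\hua G_\theta$. Also $X_3\in\V_\theta\cap\V_{\theta'}^\perp$. By \eqref{eq:adj}, $X_3[1]\in\U_{\theta'}\cap\hua H_{\theta'}$, so $h_{\theta'}(X_3)\le0$.

The cone $X_4$ of $X_2\to X$ lies in $X*X_2[1]\subset\PP(>\theta')$ and in $X_3*X'\subset\U_{\theta'}^\perp$. So $X_4\in\hua T_{\theta'}$ and $h_{\theta'}(X_4)\ge0$. Therefore $h_{\theta'}(X')\ge0$. If $X'\ne0$, then $Z(X')$ has phase in $(\theta-\frac12,\theta]$, and $h_{\theta'}(X')<0$. Hence $X'=0$.

\emph{Step 3: filtrations.} For adjacent $\theta<\theta'$, the category $\PP(\theta,\theta']=\PP(>\theta)\cap\PP(\le\theta')$ is contained in $\A_\varphi$. On it we have $h_\theta\ge0\ge h_{\theta'}$. So the central charges of its non-zero objects have phases in $[\theta,\theta']$. By Proposition~\ref{pp:pos}, the length of a filtration of such an object by non-zero objects of $\A_\varphi$ is bounded.

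Thus the truncation of any $X\in\F$ with respect to $\PP(>\theta)$ jumps only finitely often as $\theta$ varies. Define $\PP(\varphi)$ to be the intersection of the $\PP(\theta,\theta']$ over regular $\theta<\varphi<\theta'$. The jumps give Harder--Narasimhan filtrations. The support property is Proposition~\ref{pp:pos}.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $\sigma'$ be a stability condition on $\F$ with central charge $Z$. Suppose that for some $\eta<\frac12$, every $\sigma'$-semistable $X$ of phase $\varphi$ satisfies $L_e(X)\le\varphi+\eta$ and $K_e(X)\ge\varphi-\eta$ for all $e$. Then $\sigma'=\sigma_\TT$. Consequently $\sigma_\TT$ varies continuously with $b$ as long as $\TT$ stays admissible.
\end{lemma}
\begin{proof}
Let $X\in\U_\theta^\perp$. By \eqref{eq:adj}, $X\in\PP(\le\theta+1)$. Suppose that its top factor $A$ has phase $>\theta$, and let $B$ be the cone of $A\to X$. Then $B[-1]\in\PP(\le\theta)\subset\U_\theta^\perp$. So $A\in\A_\theta$, and its phase is less than $\theta+\frac12$. Thus $\U_\theta^\perp\subset\PP(<\theta+\frac12)$. Dually, $\V_\theta\subset\PP(>\theta-\frac12)$.

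The two slicings are therefore at distance at most $\eta+\frac12<1$, and so they are equal. For the last claim, deform $\sigma_\TT$ to the central charge of a nearby point. The result satisfies the hypothesis at that point, with $\eta$ small.
\end{proof}

\section{Filling in the punctures}

\subsection{Semistable reduction}
Let $\LL$ be any presentable $R$-linear category, graded or not. Write $\langle1\rangle$ for the weight shift, which is the identity in the ungraded case. Let $X\mapsto X_0$ be the reduction to $\LL\otimes_R\kk$, and let $\iota$ be its right adjoint. Reduction preserves limits, and there is a triangle $B\langle-1\rangle[1]\to(\iota B)_0\to B$.

Let $\F\subset\LL\otimes_R\kk$ be a full triangulated subcategory invariant under $\langle1\rangle$. A \emph{model} is a $q$-adically complete $X\in\LL$ with $X_0\in\F$. The \emph{generic fibre} $\F_{\rm gen}$ is the category of models with $q$ inverted. Its morphisms are $\colim_n\Hom(X,Y\langle n\rangle)$.

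\begin{proposition}\label{pp:langton}
Let $\sigma$ be a stability condition on $\F$, such that $\sigma$ and the class map are invariant under $\langle1\rangle$. Then $X\mapsto[X_0]$ is a class map on $\F_{\rm gen}$. There is a stability condition on $\F_{\rm gen}$ with the same central charge, whose semistable objects of phase $\varphi$ are those having a model with reduction in $\PP(\varphi)$. It depends continuously on $\sigma$.
\end{proposition}
\begin{proof}
For models $X$ and $Y$, the complex of morphisms of all weights is complete, and its reduction is the complex of morphisms from $X_0$ to $Y_0$. By the derived Nakayama lemma, $\Hom(X,Y)=0$ in $\F_{\rm gen}$ when $\varphi^-(X_0)>\varphi^+(Y_0)$. If $X_0\ne0$ is semistable, it has no endomorphisms of degree $-1$. Then $q$ acts injectively on the endomorphisms of $X$, so $X\ne0$ in $\F_{\rm gen}$.

Let $X$ be a model and $J=[\varphi^-(X_0),\varphi^+(X_0)]$. We claim that $X$ has a filtration in $\F_{\rm gen}$ by models with semistable reductions, whose phases lie in $J$ and decrease, and whose classes add up to $[X_0]$. By the support property the set of masses is discrete, so we may use induction on $m(X_0)$.

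Consider the models that are isomorphic to $X$ in $\F_{\rm gen}$, have the same class, and have all phases of their reduction in $J$. Among them minimize first the mass of the reduction, then its top phase $\varphi$, and then the mass of its top factor. The support property makes this possible. Replace $X$ by a minimizer. If $X_0=0$, then $X=0$. Otherwise let $A\to X_0\to B$ split off the top factor, and put $X'=\fib(X\to\iota B)$. There is a triangle
\[
B\langle-1\rangle\to X'_0\to A,
\]
and $X'_0\to X_0$ factors through $A$.

So $X'$ is a competitor whose mass and top phase are no larger, and hence they are the same. The top factor $A'$ of $X'_0$ maps injectively to $A$ in $\PP(\varphi)$, because $B$ has smaller phases. By minimality $A'\cong A$, and $X'$ is again a minimizer.

Repeat the construction, and let $\widehat A$ be the limit of the tower $\cdots\to X''\to X'\to X$. It is complete. The tower of reductions is interleaved with the tower of isomorphisms $\cdots\to A''\to A'\to A$. So $\widehat A_0=A$. The cone of $\widehat A\to X$ is a model with reduction $B$, and the claim follows by induction.

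The claim gives Harder--Narasimhan filtrations. If $X=0$ in $\F_{\rm gen}$, the filtration must be empty, so $[X_0]=0$. Hence the class map descends. Finally, the bound by $J$ shows that the construction does not increase the distance between slicings.
\end{proof}

\subsection{Removing one vertex}\label{sec:one}
Let a cellulation with vertex set $V$ and a grading $\Xi$ be given. Let $p\notin\Tri$ be an interior point of a face, and put $V'=V\cup\{p\}$. Double one side of that face so as to enclose $p$ in an undecorated bigon. Pass to graded $R$-modules and make each lift of this bigon a graded $q$-bigon. Let $\LL$ be the category of sections.

Inverting $q$ in $\LL$ gives $\C(V)$, since graded $\kk[q^{\pm1}]$-modules are vector spaces. By Lemma~\ref{lem:koszul}, $\LL\otimes_R\kk$ is the subcategory of $\C(V')$ of sections complete over $p$, for a grading with group $\Xi\times\ZZ$. In particular it contains $\F(V')$.

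\begin{lemma}\label{lem:one}\leavevmode
\numbers
\item Inverting $q$ gives a fully faithful functor $\F(V')_{\rm gen}\to\F(V)$.
\item Let $X$ be a model and $e$ an edge of the given cellulation. Any bound on the phases of the total $L_e(X_0)$ or $K_e(X_0)$ also holds for $X[q^{-1}]$.
\item Each finite section has a model whose reduction is finite and has the same class.
\item If the cellulation is as in Lemma~\ref{lem:gen}, the functor is an equivalence preserving classes.
\ends
\end{lemma}
\begin{proof}
Let $M$ be the cohomology of a total stalk of a model $X$. It is a graded module over $R[x_1,x_2]/(x_1x_2)$. The quotient $M/qM$ embeds in the cohomology of the total stalk of $X_0$, so it is finitely generated. Nakayama's lemma in each cohomological degree shows that $M$ is finitely generated. Thus $X[q^{-1}]\in\F(V)$.

It also follows that the total stalks of $X$ and $K(X)$ are finitely generated over $R$ in each degree, the former bounded above and the latter bounded below. So each cohomology object of their generic fibres has a finite filtration by subquotients of the cohomology of their reductions. This proves $2^\circ$.

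For $1^\circ$ we must show that $\Hom(X,-)$ commutes with $\colim_nY\langle n\rangle$ for each model $Y$. The terms and the colimit have stalks uniformly bounded above, so they are complete at the vertices. By Lemma~\ref{lem:spiral}, which uses only (S2), we may replace $X$ by $K(X)[-1]$. In a given degree only a truncation of $K(X)$ contributes. This involves finitely many cells, and perfect objects on each. So the colimit commutes.

For $3^\circ$, extend scalars to $R$ and use a corner object on the $q$-bigon. The reduction is the given section, passing on one side of $p$.

For $4^\circ$, apply Lemma~\ref{lem:spiral} in $\LL$. It shows that $\ind_\Omega(x\otimes R)$ is a model for finite $x$, whose generic fibre and reduction are the corresponding induced objects. These generate $\F(V)$, by Lemma~\ref{lem:gen}.
\end{proof}

By Proposition~\ref{pp:langton} and Lemma~\ref{lem:one}, an invariant stability condition on a subcategory of $\F(V')$ gives one on a subcategory of $\F(V)$. We call this \emph{descent}. It is continuous, and it does not create new semistable classes. If the first subcategory contains all finite sections, so does the second.

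\section{Hitchin bases versus stability conditions}

\subsection{From the initial triangulation to the closed surface}
Let $b_0$ be the base point and let $p$ be the point chosen in \S\ref{sec:closed}. Fix a triangulation $\TT_0$ for $b_0$ as in Lemma~\ref{lem:tri}, with vertex set $V_0\ni p$. Obtain $V_0$ from $\{p\}$ by adding one vertex at a time, as in \S\ref{sec:one}. This determines the grading.

Let $\sigma$ be an invariant stability condition on $\F(V_0)$. Repeated descent gives a stability condition on a subcategory of $\F(\{p\})$ containing all finite sections. Apply Proposition~\ref{pp:langton} to this subcategory and the ungraded category $\LL$ of \S\ref{sec:closed}. By Lemma~\ref{lem:koszul}, the reduction of a model has $\Theta_p=0$, so it is finite. Hence the generic fibre is exactly $\D$. We obtain a continuous map
\[
\pi_0\colon\Stab^{\Xi}\F(V_0)\to\Stab\D
\]
on invariant stability conditions, which restricts central charges to $\Lambda$.

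\subsection{The main result}
\begin{proof}[Proof of Theorem 1]
We show that the periods along any smooth path $b_t$, $0\le t\le1$, starting at $b_0$, lift to a path starting at $\pi_0(\sigma_{\TT_0})$.

Trivialize the family of decorated surfaces by diffeomorphisms that are holomorphic near the decorations. By \eqref{eq:local} and compactness there are $0=t_0<\dots<t_n=1$ such that $b_t$ is $\varepsilon_1$-close to $b_{t_i}$ for $t\in[t_i,t_{i+1}]$. For $i=1,\dots,n-1$, choose a triangulation $\TT_i$ for $b_{t_i}$ that refines $\TT_{i-1}$ as in Lemma~\ref{lem:tri}, $2^\circ$. Note that $\varepsilon_1$ does not depend on how fine these triangulations are.

Obtain the vertex set $V_i$ by adding one vertex at a time to the cellulation $\TT_{i-1}$. The faces keep distinct vertices. So Lemma~\ref{lem:one}, $4^\circ$, applies at each step, and descent gives a continuous map
\[
\pi_i\colon\Stab^{\Xi}\F(V_i)\to\Stab^{\Xi}\F(V_{i-1}).
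\]
By Theorem~\ref{thm:static} and Lemma~\ref{lem:unique} we have a continuous path $\sigma_{\TT_i}(t)$ for $t\in[t_i,t_{i+1}]$. We claim that
\begin{equation}\label{eq:match}
\pi_i\big(\sigma_{\TT_i}(t_i)\big)=\sigma_{\TT_{i-1}}(t_i).
\end{equation}

Let $X$ be semistable of phase $\varphi$ for the left hand side. It has an iterated reduction $X'$ which is $\sigma_{\TT_i}$-semistable of phase $\varphi$. So $L_f(X')\le\varphi\le K_f(X')$ for all edges $f$ of $\TT_i$. Apply Lemma~\ref{lem:tri}, $2^\circ$, to the sections $X'$ and $K(X')$. For each edge $e$ of $\TT_{i-1}$ we get
\[
L_e(X')\le\varphi+\tfrac12-\delta,\qquad K_e(X')\ge\varphi-\tfrac12+\delta .
\]
The same bounds hold for $X$, by Lemma~\ref{lem:one}, $2^\circ$. Now Lemma~\ref{lem:unique} gives \eqref{eq:match}.

Therefore the paths $\pi_0\pi_1\cdots\pi_i(\sigma_{\TT_i}(t))$ join up to the required lift. The central charge map is a local homeomorphism from a Hausdorff space. By the monodromy theorem the lifts define a map on the universal cover. It is holomorphic because the periods are. Each semistable class is a semistable class of some $\sigma_{\TT_i}(t)$, so the inequality follows from Proposition~\ref{pp:pos}.
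\end{proof}

\subsection{Smooth spectral curves}
\begin{proof}[Proof of Corollary 2]
Let $\Sigma$ be the spectral curve. A path labelled by a root lifts to a difference of paths on two sheets of $\Sigma$. This identifies $\Lambda_\RR$ with the kernel of $H_1(\Sigma;\RR)\to H_1(C;\RR)$, which is a local system on the whole smooth locus $\B^{\rm sm}\supset\B^\circ$.

Let $b\in\B^{\rm sm}$. The preimage in $\Sigma$ of small discs around the branch points is a union of discs. So $H^1(\Sigma)$ has a basis of closed forms $\omega$ vanishing there. Transport them to the nearby curves. Outside the discs the differences $\lambda_i-\lambda_j$ between sheets are bounded away from zero. Hence $|\omega_i-\omega_j|\le C_1|\lambda_i-\lambda_j|$, uniformly near $b$. It follows that $\|\cdot\|_{b'}$ is bounded below by a fixed norm for all $b'\in\B^\circ$ near $b$.

By Theorem~1, the support constant is therefore uniformly bounded near any given path in $\B^{\rm sm}$. Approximate this path by one in $\B^\circ$, and lift the latter. The stability conditions on the lift deform over balls of uniform radius, so the given path lifts too.
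\end{proof}

\section{Proof of Proposition~\ref{pp:key}}\label{sec:key}
We realize rational approximations of $h_\theta$ as dimensions of vector spaces.

\subsection{Preparation}
Fix $\theta$ and $\sigma\in\Stab^\circ$. Let $h\colon\mathsf N\to\ZZ$ be positive on the simples of $\PP(\theta,\theta+1]$. This heart corresponds to a $\Br$-translate of $\Pi$. Let $P(\sigma,h)\in\per\Pi$ be the sum of summands of that translate such that $\dim\Hom(P(\sigma,h),Y)=h(Y)$ for all $Y$ in the heart. Then
\begin{equation}\label{eq:proj}
P(\sigma,h)>\theta,\qquad\Hom(P(\sigma,h),Y[n])=0\quad\text{for }Y>\theta,\ n>0 .
\end{equation}

\begin{lemma}\label{lem:open}
Let $P_1,\dots,P_n\in\per\Pi$ satisfy $\Hom(P_j,P_i[l])=0$ for $j\ge i$ and $l>0$. Let $M$ be a perfect $\Pi[t]$-module. If one fibre $M_{t_0}$ lies in $P_n*\dots*P_1$, then all but finitely many fibres do.
\end{lemma}
\begin{proof}
Localize at $t_0$. The complex $\Hom^\bullet(P_n,M)$ has finitely generated cohomology in each degree, and its fibre has none in positive degrees. By Nakayama's lemma it has none in positive degrees itself. So the map $P_n\to M_{t_0}$ extends to a neighbourhood of $t_0$. Apply induction to its cone. For $n=0$, a perfect module with zero fibre vanishes nearby.
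\end{proof}

\begin{lemma}\label{lem:triangle}
Suppose that $\sigma_1\le\sigma_2\le\sigma_3$, that $\sigma_3-\sigma_1\le1$, and that $h_2=h_1+h_3$. Then the objects $P_i=P(\sigma_i,h_i)$ satisfy $P_2\in P_3*P_1$.
\end{lemma}
\begin{proof}
We may assume that the heart of $\sigma_3$ is standard, so $P_3\in\operatorname{add}\Pi$. By \eqref{eq:proj}, both $P_1$ and $P_2$ are cones of maps in $\operatorname{add}\Pi$. After adding identity maps, we may assume that these two maps have the same source $A$. Let $B$ be the target for $P_1$. Comparing classes shows that the target for $P_2$ is $B\oplus P_3$.

Consider the vector space $\Hom(A,B\oplus P_3)$. It contains a map with cone $P_2$, and a map whose first component has cone $P_1$. By Lemma~\ref{lem:open} with $n=1$, a general map on the line through these two has both properties. The octahedral axiom gives the triangle.
\end{proof}

\subsection{A section with projective stalks}
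Divide each decorated face into triangles by its radii. The functionals $\im(e^{-\pi i\theta}Z_s)$, for edges and radii $s$, add up to zero around each triangle. Since $\theta$ is regular, each is positive on the simples of its heart. The linear conditions are rational and positivity is open. So we can approximate this system by $h_s/n$, where $n\ge1$ and the $h_s$ are integral and have the same two properties. Put $P_s=P(\sigma_s,h_s)$.

\begin{lemma}\label{lem:G}
There is a section $G\in\C(V)$ with $K_e(G)\cong P_e$ for all edges $e$.
\end{lemma}
\begin{proof}
We first find, on each face, an object whose restrictions are the $P_e$. For a triangle this follows from (A1) and Lemma~\ref{lem:triangle}.

Consider a decorated face, with sides $e_1,\dots,e_d$ and radii $r_1,\dots,r_{d+1}$ in anticlockwise order. Here $r_{d+1}$ is $r_1$ after one turn. Write $P_i=P_{e_i}$ and $Q_i=P_{r_i}$. The monodromy and the full turn give
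\[
Q_{d+1}\cong\phi_S(Q_1)[-2].
\]
By Lemma~\ref{lem:triangle} there are triangles $P_i\to Q_{i+1}\to Q_i$. So the fibre of the composite $Q_{d+1}\to Q_1$ lies in $P_d*\dots*P_1$. This composite is zero, by \eqref{eq:proj} and the last part of (A1). Hence
\[
\phi_S(Q_1)[-2]\oplus Q_1[-1]\in P_d*\dots*P_1 .
\]

Let $u\colon Q_1\to\phi_S(Q_1)$ be the natural map. The object above is the fibre at $t=0$ of the family $\Cone(tu)[-2]$. Its other fibres are $\Hom^\bullet(S,Q_1)\otimes S[-1]$. By (A1) we have $\sigma_{e_1}\le\dots\le\sigma_{e_d}$, so Lemma~\ref{lem:open} applies. It gives
\[
\Hom^\bullet(S,Q_1)[-1]\otimes S\in P_d*\dots*P_1,
\]
which is an object of the form \eqref{eq:face}.

Glue these objects along the edges, shift by $[-1]$ and pull back to the covering. We obtain $G$ with $L_e(G)=P_e[-1]$. A full turn about a vertex acts on this stalk by an element of $\Hom(P_e,P_e[2])=0$. So all $\Theta_p(G)$ vanish, and $K_e(G)=P_e$.
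\end{proof}

\subsection{End of the proof}
By Lemmas~\ref{lem:spiral} and~\ref{lem:G},
\begin{equation}\label{eq:G}
\Hom^\bullet(G,e\otimes Y)=\Hom^\bullet(P_e,Y).
\end{equation}
By Lemma~\ref{lem:gen} and \S\ref{sec:schober}, the objects $e\otimes Y$ with $Y$ finite generate $\F$ up to summands and span its Grothendieck group rationally. So $\Hom^\bullet(G,X)$ is finite-dimensional for $X\in\F$. Moreover $\chi(G,X)/n$ tends to $h_\theta(X)$ as the approximation improves.

Let $X\in\U_\theta\cap\hua H_\theta$. We have $G\in\V_\theta$ by \eqref{eq:proj}. By Lemma~\ref{lem:t}, $X$ is right orthogonal to the aisle $\V_\theta[1]$ of $\C(V)$. So $\Hom^l(G,X)=0$ for $l<0$.

On the other hand, $X$ is compact by Lemma~\ref{lem:gen}, and $\U_\theta$ is generated by the compact objects $e\otimes Y$ with $Y>\theta$ perfect. Hence $X$ is a summand of a finite extension of such objects (cf.\ \cite[Appendix]{KN}). By \eqref{eq:G} and \eqref{eq:proj}, $\Hom^l(G,X)=0$ for $l>0$.

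Thus $\chi(G,X)=\dim\Hom(G,X)\ge0$, and in the limit $h_\theta(X)\ge0$. \qed

\section{Further studies}\label{sec:further}

\subsection{Comparison of categories}
We expect $\D$ to be 3-Calabi--Yau, to be closely related to the category of \cite{H} in type $A_1$, and to model the Fukaya category of the threefold of \cite{DDP}. None of this is proved or used here. Likewise, we bound the masses of semistable classes, but we do not construct the exact spectral network representatives predicted in \cite{HKS}.

\subsection{Twist groups}
Our lift is fixed by an initial triangulation. It should be independent of this choice, and equivariant for a monodromy action of $\pi_1\B^\circ$ on $\D$. The braid twist along a matching arc should then act as the spherical twist along the object of Proposition~\ref{pp:sph}. Determining the kernel of this action would extend the main theorem of \cite{Q} to Hitchin systems.

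\begin{thebibliography}{99}
\bibitem{Ba} A.~Bayer, A short proof of the deformation property of Bridgeland stability conditions, arXiv:1606.02169.
\bibitem{BLM} A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry and P.~Stellari, Stability conditions in families, \emph{Publ. Math. IH\'ES} 133 (2021).
\bibitem{BDG} J.-D.~Boissonnat, R.~Dyer and A.~Ghosh, Delaunay stability via perturbations, \emph{Int. J. Comput. Geom. Appl.} 24 (2014).
\bibitem{B1} T.~Bridgeland, Stability conditions on triangulated categories, \emph{Ann. of Math.} 166 (2007).
\bibitem{B2} T.~Bridgeland, Stability conditions and Kleinian singularities, \emph{IMRN} (2009).
\bibitem{BS} T.~Bridgeland and I.~Smith, Quadratic differentials as stability conditions, \emph{Publ. Math. IH\'ES} 121 (2015).
\bibitem{C1} M.~Christ, Ginzburg algebras of triangulated surfaces and perverse schobers, arXiv:2101.01939.
\bibitem{C2} M.~Christ, Relative Calabi--Yau structures and perverse schobers on surfaces, arXiv:2311.16597.
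\bibitem{C3} M.~Christ, Induction in perverse schobers and cluster tilting theory, arXiv:2509.01689.
\bibitem{C4} M.~Christ, Cluster theory of topological Fukaya categories. Part II: Higher Teichm\"uller theory, arXiv:2510.05925.
\bibitem{CHQ} M.~Christ, F.~Haiden and Y.~Qiu, Perverse schobers, stability conditions and quadratic differentials I, arXiv:2303.18249.
\bibitem{DDP} D.-E.~Diaconescu, R.~Donagi and T.~Pantev, Intermediate Jacobians and ADE Hitchin systems, \emph{Math. Res. Lett.} 14 (2007).
\bibitem{GMN} D.~Gaiotto, G.~Moore and A.~Neitzke, Spectral networks, \emph{Ann. Henri Poincar\'e} 14 (2013).
\bibitem{H} F.~Haiden, 3-d Calabi--Yau categories for Teichm\"uller theory, \emph{Duke Math. J.} 173 (2024).
\bibitem{HKKP} F.~Haiden, L.~Katzarkov, M.~Kontsevich and P.~Pandit, Towards categorical K\"ahler geometry, arXiv:2609.00978.
\bibitem{HKS} F.~Haiden, L.~Katzarkov and C.~Simpson, Spectral networks and stability conditions for Fukaya categories with coefficients, arXiv:2112.13623.
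\bibitem{HK} R.~S.~Huerfano and M.~Khovanov, A category for the adjoint representation, \emph{J. Algebra} 246 (2001).
\bibitem{I} A.~Ikeda, Mass growth of objects and categorical entropy, \emph{Nagoya Math. J.} 244 (2021).
\bibitem{KS} M.~Kapranov and V.~Schechtman, Perverse schobers, arXiv:1411.2772.
\bibitem{KN} B.~Keller and P.~Nicol\'as, Weight structures and simple dg modules for positive dg algebras, \emph{IMRN} (2013).
\bibitem{KT} O.~Kidwai and G.~Tahar, Spectral networks for polynomial cubic differentials, arXiv:2507.07971.
\bibitem{KQ} A.~King and Y.~Qiu, Cluster exchange groupoids and framed quadratic differentials, \emph{Invent. Math.} 220 (2020).
\bibitem{L} S.~Langton, Valuative criteria for families of vector bundles on algebraic varieties, \emph{Ann. of Math.} 101 (1975).
\bibitem{LS} Y.~Lekili and E.~Segal, Equivariant Fukaya categories at singular values, arXiv:2304.10969.
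\bibitem{Lu} J.~Lurie, \emph{Higher Algebra}, 2017.
\bibitem{PS} J.~Pascaleff and N.~Sibilla, Topological Fukaya category and mirror symmetry for punctured surfaces, \emph{Compos. Math.} 155 (2019).
\bibitem{Q} Y.~Qiu, Decorated marked surfaces: spherical twists versus braid twists, \emph{Math. Ann.} 365 (2016).
\bibitem{S} I.~Smith, Floer theory of higher rank quiver 3-folds, arXiv:2002.10735.
\bibitem{W} D.~Wu, Riemann--Hilbert problems from rank 3 WKB spectral networks, arXiv:2311.03922.
\end{thebibliography}
\end{document}
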